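\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ep}{\varepsilon}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ld}{\operatorname{lead}}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title[CscK metrics on compactifications of Lie groups]{Constant scalar curvature K\"ahler metrics on polarized compactifications of Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition on the moment polytope for a normal polarized compactification of a reductive group to carry a singular constant scalar curvature K\"ahler metric. Nothing is assumed about the singularities or the polarization. We also show that the condition cannot be relaxed to $K$-polystability: in every dimension at least three there is a $K$-polystable polarized toric manifold with no such metric.
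\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected complex reductive group of dimension $n$ and rank $r$, with maximal compact subgroup $K$ and maximal torus $T^{\mathbb C}$. We write $\fa$ for the non-compact part of the Lie algebra of $T^{\mathbb C}$, $W$ for the Weyl group and $\Phi_+\subset\fa^*$ for the positive roots. Fixing a $W$-invariant inner product, we put
$$\rho=\frac12\sum_{\alpha\in\Phi_+}\alpha,\qquad \pi(y)=\prod_{\alpha\in\Phi_+}\langle\alpha,y\rangle^2 .$$

A \emph{polarized compactification} $(M,L)$ of $G$ is a normal projective $G\times G$-variety $M$ with open orbit $G$, together with an ample linearized $\mathbb Q$-line bundle $L$. Let $P\subset\fa^*$ be the moment polytope of the closure $Z$ of $T^{\mathbb C}$, and $P_+$ its intersection with the positive chamber. Let $bar(P_+)$ be the barycenter of $P_+$ for the measure $\pi\,dy$. The following theorem is due to Delcroix \cite{De1} for smooth $M$, and to Li, Tian and Zhu \cite{LTZ} as stated.

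\begin{theo}\label{old}
Suppose that $L=-K_M$ and that $P$ is fine, i.e.\ each vertex lies on exactly $r$ facets. Then $M$ has a singular K\"ahler-Einstein metric if and only if
\begin{equation}\label{bary}
bar(P_+)\in2\rho+\Xi,
\end{equation}
where $\Xi$ is the relative interior of the cone spanned by $\Phi_+$.
\end{theo}

Fineness is now known to be superfluous. Indeed, \eqref{bary} is equivalent to $K$-polystability \cite{De2}, and the Yau-Tian-Donaldson conjecture holds for all $\mathbb Q$-Fano varieties \cite{Li,LXZ}. The hypothesis that remains is $L=-K_M$, and our purpose is to remove it.

Write $P=\bigcap_A\{l_A:=\lambda_A-\nu_A(y)\ge0\}$ with primitive integral normals $\nu_A$. Let $d\sigma$ be the measure on the facets given by $d\sigma\wedge d\nu_A=\pm dy$, and let $\partial^+P=\partial P\cap P_+$. Following Donaldson \cite{Do1} and Alexeev-Katzarkov \cite{AK}, we set
$$\cL(f)=\int_{\partial^+P}f\pi\,d\sigma+\int_{P_+}f\,(2\partial_\rho\pi-\bar S\pi)\,dy .$$
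Here $\partial_\rho$ is the derivative in the direction $\rho$, and the constant $\bar S$ is determined by $\cL(1)=0$. Let $\cC$ be the set of $W$-invariant lower semi-continuous convex functions on $P$ which are finite in the interior and $\pi d\sigma$-integrable on $\partial^+P$. Our condition is
\begin{equation}\label{stab}
\cL(f)\ge0\ \text{ for all }f\in\cC,\ \text{ with equality only if $f$ is affine.}
\end{equation}

By a singular constant scalar curvature K\"ahler (cscK) metric we mean a $K\times K$-invariant positive current with bounded potentials which is a cscK metric on $M_{\rm reg}$ and minimizes the K-energy (Definition \ref{def}).

\begin{theo}\label{main1}
Let $(M,L)$ be any polarized compactification of $G$. Then $2\pi c_1(L)$ contains a singular cscK metric if and only if \eqref{stab} holds. The metric is unique up to the action of the center of $G$.
\end{theo}

When $L=-K_M$, condition \eqref{stab} is \eqref{bary} and the metric is K\"ahler-Einstein (Section 5.2). So Theorem \ref{main1} contains the existence statement of Theorem \ref{old}, without fineness.

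For smooth $M$, Theorem \ref{main1} follows from \cite{LZZ,CC,De3}; see \cite{BJ,DZ,Tr} for arbitrary polarized manifolds. On singular varieties, coercivity of the K-energy was shown to give a cscK metric by Pan and T\^o \cite{PT}, who use \cite{BJT} and a resolution of Fano type, and recently by Y.~Liu \cite{YL} for all polarized klt varieties. These results need $K_M$ to be $\mathbb Q$-Cartier. This usually fails when $P$ is not fine, and we do not assume it.

Since \eqref{bary} is $K$-polystability, one would like to say the same of \eqref{stab}. Equivariant test configurations correspond to the \emph{rational piecewise linear} functions in $\cC$, and $\cL$ computes their Futaki invariants \cite{Do1,AK}. Thus equivariant $K$-polystability reads
\begin{equation}\label{kps}
\text{\eqref{stab} holds for all rational piecewise linear }f\in\cC .
\end{equation}
The Yau-Tian-Donaldson conjecture, in the form studied in \cite{Do1} for toric manifolds and in \cite{AK} for group compactifications, predicts that \eqref{kps} gives a cscK metric. Donaldson proved this for toric surfaces \cite{Do2}. We show that it fails in all higher dimensions.

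\begin{theo}\label{main2}
Let $G=(\mathbb C^*)^3\times G'$, where $G'$ is trivial or has a smooth polarized compactification with a cscK metric. Then $G$ has a smooth polarized compactification $(M,L)$ which satisfies \eqref{kps}, but has no cscK or extremal metric in $2\pi c_1(L)$.

If $G=(\mathbb C^*)^n$ with $n\ge3$, then $(M,L)$ can be taken $K$-polystable with respect to all normal ample test configurations, equivariant or not.
\end{theo}

For instance, $G'$ may be a torus, $GL_m(\mathbb C)$, $PGL_m(\mathbb C)$ or $SO_4(\mathbb C)$. The conjecture for general polarized manifolds was disproved by J.~Liu \cite{JL}. His example is a fivefold, ruled over a product of curves of high genus, and so it leaves the toric case open. Like his example, ours uses an idea of Apostolov, Calderbank, Gauduchon and T{\o}nnesen-Friedman \cite{ACGT}: the obstruction is an irrational double root of a polynomial. There the curvatures of the base curves serve as free rational parameters. A Delzant polytope has no such parameters, and we replace them by solutions of a Waring-type problem. We do not decide whether \eqref{kps} suffices for semisimple $G$, nor whether real piecewise linear functions suffice in \eqref{stab}.

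To prove Theorem \ref{main1} we take a limit of extremal metrics on a resolution, as in \cite{PT}, with estimates modelled on those of Chen and Cheng \cite{CC}. Two features of $G$ make up for the missing canonical bundle. The polytope gives a uniform entropy bound, and the Haar measure yields a finite measure with positive Ricci curvature.

The paper is arranged as follows. Section 2 expresses the K-energy through Legendre functions. Section 3 constructs the approximating metrics, Section 4 estimates them, and Section 5 proves Theorem \ref{main1}. Section 6 shows that \eqref{kps} implies $K$-polystability for toric manifolds. Section 7 contains the example.

\section{Preliminary on $K\times K$-invariant metrics}

\subsection{Legendre functions}
A change of linearization translates $P$ in a $W$-fixed direction, so we may assume that the origin $O$ is interior to $P$. Call $u\in\cC$ \emph{normalized} if $u\ge u(O)=0$. This can be arranged by subtracting a $W$-invariant affine function. For such $u$ put $\|u\|=\int_{\partial^+P}u\pi\,d\sigma$.

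\begin{lemm}\label{norm}
For normalized $u$ and $0\le s<1$,
$$\int_{P_+\setminus sP_+}u\pi\,dy\le C(1-s)\|u\|,\qquad \int_{P_+}(u\,\partial_\rho\pi+|\nabla u|\pi)\,dy\le C\|u\| .$$
The constant depends only on $G$, on the normals $\nu_A$, and on an upper bound for the $\lambda_A$.
\end{lemm}

\begin{proof}
The first inequality follows from $u(sy)\le u(y)$ in polar coordinates. On $P_+$ we have $\partial_\rho\pi\ge0$, and $\nabla u$ is dominant. So $\rho(\nabla u)$ is non-negative and controls the semisimple part of $\nabla u$. The divergence theorem gives
$$\int_{P_+}(u\,\partial_\rho\pi+\rho(\nabla u)\pi)\,dy\le C\|u\|.$$
On a chord in a $W$-fixed direction, $\pi$ is constant and the variation of $u$ is at most the sum of its two end values. This bounds the central part of $\nabla u$.
\end{proof}

Writing elements of $G$ as $k_1\exp(x/2)k_2$, we identify $K\times K$-invariant functions with $W$-invariant functions of $x\in\fa$. Plurisubharmonic functions then correspond to convex ones \cite{AL}. An invariant positive current in $2\pi c_1(L)$ has the form $\omega=\ddb\psi$ on $G$. Its potentials on $M$ are bounded exactly when the Legendre function $u$ of $\psi$ is bounded on $P$.

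Let $\cH$ be the set of those bounded $u$ for which $\omega$ is a K\"ahler metric on $G$. For $u\in\cH$, the map $x=\nabla u(y)$ is a diffeomorphism from ${\rm Int}(P)$ to $\fa$. Up to constant factors, which we drop, the Haar measure and the volume form are given on the positive chamber $\fa_+$ by \cite{De1}
\begin{equation}\label{vol}
dV_G=J\,dx,\quad J=e^{2\rho(x)}\prod_{\alpha\in\Phi_+}(1-e^{-\alpha(x)})^2,\quad \omega^n=\pi\,dy .
\end{equation}

\subsection{The reduced K-energy}
For $u\in\cH$, with $(u^{ij})=(u_{ij})^{-1}$, we set
\begin{align*}
\cK(u)&=\cL(u)-\int_{P_+}\Big(\log\det(u_{ij})+2\sum_{\alpha\in\Phi_+}\log(1-e^{-\alpha(\nabla u)})\Big)\pi\,dy,\\
D(u,f)&=\int_{P_+}\Big(u^{ij}f_{ij}+\sum_{\alpha\in\Phi_+}\frac{2\alpha(\nabla f)}{e^{\alpha(\nabla u)}-1}\Big)\pi\,dy .
\end{align*}
The integrand of $D$ is non-negative when $f$ is convex and $W$-invariant, and it is bounded when $f=u$. For $\delta>0$, apply $\log t\le t$ to $t=\det(u_{ij})e^{-\delta|\nabla u|}$ and change variables. This gives
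\begin{equation}\label{low}
\cK(u)\ge\cL(u)-\delta\int_{P_+}|\nabla u|\pi\,dy-C_\delta .
\end{equation}
So $\cK$ takes values in $(-\infty,+\infty]$. On smooth $M$ it is Mabuchi's K-energy, by \cite{LZZ} or by Lemma \ref{ibp} below.

\begin{defi}\label{def}
A singular cscK metric is a $K\times K$-invariant closed positive current in $2\pi c_1(L)$ with bounded local potentials, which is a K\"ahler metric of constant scalar curvature on $M_{\rm reg}$, and at whose Legendre function $\cK$ is finite and minimal in $\cH$.
\end{defi}

The next formula is essentially contained in \cite{Do1,AK,LZZ}.

\begin{lemm}\label{ibp}
Let $M$ be smooth, and let $u$ correspond to a smooth K\"ahler metric on $M$ with scalar curvature $S$. For $f\in C^\infty(P)$, and also for $f=u$,
$$D(u,f)=\int_{\partial^+P}f\pi\,d\sigma+\int_{P_+}f\,(2\partial_\rho\pi-S\pi)\,dy .$$
\end{lemm}

\begin{proof}
On invariant functions, $\Delta h=\pi^{-1}(\pi u^{ij}h_j)_i$. Since $S=-\Delta\log(\omega^n/dV_G)$, we get from \eqref{vol}
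$$S\pi=-(\pi u^{ij})_{ij}+{\rm div}(\pi X),\qquad X=2\rho+\sum_\alpha\frac{2\alpha}{e^{\alpha(\nabla u)}-1}.$$
The variety $Z$ is smooth, being a component of the fixed locus of $T^{\mathbb C}$ acting by conjugation. Hence $u-\sum_Al_A\log l_A$ is smooth on $P$.

Multiply the formula for $S\pi$ by $f$ and integrate by parts. As in \cite{Do1}, the first term gives $\int_{\partial^+P}f\pi\,d\sigma-\int_{P_+} u^{ij}f_{ij}\pi\,dy$. The walls contribute nothing, since $\pi$ vanishes there to second order.

For the second term, $\langle\alpha,y\rangle\coth(\alpha(x)/2)$ is bounded, because it is the squared length of a holomorphic vector field on $M$ \cite{De1}. Thus $\pi X$ is bounded and vanishes on the walls. On a facet of $\partial^+P$, either $\alpha(\nu_A)=0$ or $\alpha(\nabla u)\to+\infty$. So $X-2\rho$ has no flux there, and the formula follows.

For $f=u$, use $f(y)=u(sy)$ and let $s\uparrow1$. Since $l_A(sy)\ge sl_A(y)$, the integrand of $D$ is dominated by $C(1+\sum_A|\log l_A|)$.
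\end{proof}

Let $\cC^\infty$ denote the $W$-invariant functions which are smooth and convex near $P$. For $u\in\cH$ we consider the inequality
\begin{equation}\label{EL}
\cL(f)\ge D(u,f)\qquad\text{for all }f\in\cC^\infty .
\end{equation}

\begin{lemm}\label{var}
\begin{enumerate}
\item If $u$ is a finite minimizer of $\cK$, then \eqref{EL} holds.
\item If \eqref{EL} holds for some $u\in\cH$, then \eqref{stab} holds.
\item If \eqref{EL} holds and $\cL(u)\le D(u,u)$, then $u$ is a finite minimizer of $\cK$. It is the only one up to affine functions.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Divide $\cK(u+sf)-\cK(u)\ge0$ by $s$ and let $s\downarrow0$. The integrand in $\cK$ is concave in $u$, so monotone convergence applies.

(2) By \eqref{EL}, $\cL$ vanishes on $W$-invariant affine functions. Let $f\in\cC$ be normalized. Dilating and mollifying, we find $f_j\in\cC^\infty$ with $f_j\to f$ locally uniformly and $\cL(f_j)\to\cL(f)$. For a cut-off function $0\le\eta\le1$ supported in ${\rm Int}(P_+)$, we obtain
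$$\cL(f)\ge\int\eta\pi u^{ij}\,df_{ij}+\int\eta\pi\sum_\alpha\frac{2\alpha(\nabla f)}{e^{\alpha(\nabla u)}-1}\,dy\ge0 ,$$
where $(df_{ij})$ is the Hessian measure of $f$. If $\cL(f)=0$, then $f$ is affine on $P_+$ and every root kills its gradient. So $f$ is affine on $P$.

(3) The bound $D(u,|y|^2)<\infty$ gives $\cK(u)<\infty$. For $\tilde u\in\cH$, apply \eqref{EL} to $\tilde u(sy)$ and use Fatou's lemma to get $\cL(\tilde u)\ge D(u,\tilde u)$. By concavity,
$$\cK(\tilde u)-\cK(u)\ge\big(\cL(\tilde u)-D(u,\tilde u)\big)-\big(\cL(u)-D(u,u)\big)\ge0 .$$
Equality forces $\tilde u_{ij}=u_{ij}$, since $\log\det$ is strictly concave.
\end{proof}

\section{Extremal metrics on a resolution}

In this section and the next we assume \eqref{stab}. Let $Y\to M$ be a projective $G\times G$-equivariant resolution which is an isomorphism over $M_{\rm reg}$, and let $E$ be the preimage of the singular set. We choose it so that the negative of some effective divisor with support $E$ is relatively ample.

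Fix an ample linearized bundle $L'$ on $Y$, with polytope $P'\ni O$. For rational $\ep>0$, the polarization $L_\ep=L+\ep L'$ of $Y$ has polytope $P_\ep=P+\ep P'$. The normals of $P_\ep$ do not depend on $\ep$, and its boundary measure converges weakly to that of $P$ as $\ep\to0$.

Define $\cL_\ep$ and $\cK_\ep$ on $P_\ep$ as before, but replace $\bar S$ by the unique $W$-invariant affine function $S_\ep$ for which $\cL_\ep$ vanishes on all $W$-invariant affine functions. By \eqref{stab}, $S_\ep\to\bar S$. From now on, $C$ and $c$ denote positive constants independent of small $\ep$.

\begin{lemm}\label{unif}
Let $\ep_j\to0$, and let $u_j$ be normalized on $P_{\ep_j}$ with $\|u_j\|\le C$. Then a subsequence converges locally uniformly in ${\rm Int}(P)$ to a normalized $u\in\cC$, and $\cL(u)\le\liminf\cL_{\ep_j}(u_j)$.

Moreover, there is $\lambda>0$ such that $\cL_\ep(u)\ge\lambda\|u\|$ for all small $\ep$ and all normalized $u$ on $P_\ep$.
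\end{lemm}

\begin{proof}
By Lemma \ref{norm} and convexity, the $u_j$ are locally bounded. So they subconverge to some $u$, and the same lemma gives $\int u_j\pi\,dy\to\int u\pi\,dy$. Fatou's lemma applies to $\int u_j\partial_\rho\pi\,dy$. From $u_j(y)\ge u_j(sy)$ we get $\liminf\|u_j\|\ge\|u(s\,\cdot)\|$ for each $s<1$, and hence $\liminf\|u_j\|\ge\|u\|$. This proves the first claim.

If the second claim fails, we can take $\|u_j\|=1$ and $\limsup\cL_{\ep_j}(u_j)\le0$. Then $\bar S\int u\pi\,dy\ge1$, so $u$ is not affine. But $\cL(u)\le0$, contrary to \eqref{stab}.
\end{proof}

We use the following theorem of He \cite[Theorem 4]{He}, which extends \cite{CC}. Let $K_0$ be a maximal compact subgroup of the reduced automorphism group of a compact K\"ahler manifold. Suppose that, on $K_0$-invariant potentials, the modified K-energy is bounded below and proper for the $d_1$-distance modulo $K_0^{\mathbb C}$. Then the class contains a $K_0$-invariant extremal metric.

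\begin{prop}\label{ext}
For small $\ep$ there is a $K\times K$-invariant K\"ahler metric $\omega_\ep\in2\pi c_1(L_\ep)$ on $Y$ with scalar curvature $S_\ep(y)$, whose Legendre function $u_\ep$ is normalized and satisfies
\begin{equation}\label{bd}
\int_{(P_\ep)_+}|\nabla u_\ep|\pi\,dy+\|u_\ep\|+D(u_\ep,|y|^2)\le C .
\end{equation}
\end{prop}

\begin{proof}
Choose $K_0$ containing the image of $K\times K$. The extremal vector field commutes with $K_0$, hence with $G\times G$, so it comes from the center of $G$. Its potential is therefore a $W$-invariant affine function of $y$, and by Lemma \ref{ibp} it is $S_\ep$.

Along a path of invariant potentials $\varphi_t$ we have $\dot u=-\dot\varphi$. By Lemma \ref{ibp}, the derivative of the modified K-energy is
$$\int\dot u\,(S-S_\ep)\pi\,dy=\cL_\ep(\dot u)-D(u,\dot u).$$
So this energy is $\cK_\ep$ up to a constant.

The center of $G$ preserves $\cK_\ep$ and can be used to normalize $u$. Then \eqref{low} and Lemmas \ref{norm} and \ref{unif} give $\cK_\ep(u)\ge\frac\lambda2\|u\|-C$. On the other hand, $u\ge0$ bounds $\varphi$ from above, and the Monge-Amp\`ere energy of $\varphi$ is $-\int u\pi\,dy$ up to normalization. Thus Aubin's $J$-functional, which is comparable to $d_1$, is bounded by a multiple of $1+\|u\|$. He's theorem now gives $\omega_\ep$, and we normalize it by the center.

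Finally, as in \cite{Do1,CLS}, Lemma \ref{ibp} gives
$$\lambda\|u_\ep\|\le\cL_\ep(u_\ep)=D(u_\ep,u_\ep)\le C,\qquad D(u_\ep,|y|^2)=\cL_\ep(|y|^2)\le C .$$
The gradient bound follows from Lemma \ref{norm}.
\end{proof}

\section{A priori estimates}

Let $\omega_0\in2\pi c_1(L)$ be the pull-back to $Y$ of an invariant Fubini-Study form, and let $\omega_Y\in2\pi c_1(L')$ be an invariant K\"ahler form. Put $\theta=\omega_0+\ep\omega_Y$, which equals $\ddb\psi_\theta$ on $G$. Dropping the index $\ep$, we write
$$\omega=\theta+\ddb\varphi,\quad\sup\varphi=0,\quad\omega^n=e^F\omega_Y^n,\quad w=\tr_{\omega_Y}\omega,\quad\tau=\tr_\omega\omega_Y .$$
The symbol $\Delta$ refers to $\omega$. The scalar curvature $S$ of $\omega$ is uniformly bounded.

There is a function $\beta=c\log|s_E|^2\le0$, where $s_E$ is a section vanishing exactly on $E$, such that $\omega_0+\ddb\beta\ge c'\omega_Y$ off $E$. Let $\tilde\varphi=\varphi-\beta$. Then $\Delta\tilde\varphi\le n-c'\tau$, while $|\Delta F|\le C(1+\tau)$. So for a fixed large $\Lambda$,
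\begin{equation}\label{two}
\Delta(F+\Lambda\tilde\varphi)\le C-2\tau,\qquad\Delta(F-\Lambda\tilde\varphi)\ge-C .
\end{equation}

\subsection{Potential and volume ratio}
The auxiliary equation below is due to Chen and Cheng \cite{CC}. It is used in a similar way in \cite{YL}.

\begin{lemm}\label{c0}
We have $|\varphi|\le C$ and $|F|\le C-\Lambda\beta$.
\end{lemm}

\begin{proof}
Write $\omega_Y^n=e^{-\chi}dV_G$. Since $-K_Y$ is a difference of ample bundles, $\chi$ is at bounded distance from a homogeneous piecewise linear function $\chi_0$. Suppose that $\chi_0(x)\le2\rho(x)$ for some $x\ne0$ in $\overline{\fa_+}$. Then $e^{-\chi}J$ is bounded below on a half-cylinder parallel to $x$, and $Y$ has infinite volume. This is absurd. Hence on $\fa_+$,
\begin{equation}\label{chi}
c|x|-C\le\chi-2\rho(x)\le C(1+|x|),\qquad c|x|-C\le\psi_\theta\le C(1+|x|),
\end{equation}
where the bounds on $\psi_\theta$ hold because $O$ is interior to $P$.

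\emph{Step 1.} By \eqref{vol} and \eqref{chi},
$$F\le C(1+|\nabla u|)+\log\det(u^{ij})+2\sum_\alpha\log\Big(\langle\alpha,y\rangle+\frac{\langle\alpha,y\rangle}{e^{\alpha(\nabla u)}-1}\Big).$$
So \eqref{bd} bounds $\int\max(F,0)\,\omega^n$. As $-Fe^F\le1$, the $\omega^n$-average $N$ of $\sqrt{1+F^2}$ is bounded. By Yau's theorem there is an invariant smooth $v$ with
$$\omega_v^n:=(\theta+\ddb v)^n=N^{-1}\sqrt{1+F^2}\,\omega^n,\qquad\sup v=0 .$$
The arithmetic-geometric mean inequality gives
\begin{equation}\label{amgm}
\tr_\omega\omega_v\ge c\,|F|^{1/n}.
\end{equation}
The function $\psi_\theta+v$ is convex with gradient in $P_\ep$, and $\sup v=0$ bounds its value at $x=0$ from below. Hence $v\ge-C(1+|x|)$.

\emph{Step 2.} The function $\psi_\rho=\log\sum_{\sigma\in W}e^{2\rho(\sigma x)}$ is smooth and plurisubharmonic on $G$, and it equals $2\rho(x)+O(1)$ on $\fa_+$. Put
$$B=\log\frac{\omega^n}{e^{-\delta\psi_\theta-\psi_\rho}dV_G}=F-\chi+\delta\psi_\theta+\psi_\rho .$$
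By \eqref{chi}, we can fix $\delta>0$ so small that $B\le F+C-c|x|$. Since $dV_G$ is Ricci flat, $\Delta B\ge-S+\delta\tr_\omega\theta$.

For $0<\delta'\le\delta$, the function $B+\delta'v$ attains its maximum in $G$, and
$$\Delta(B+\delta'v)\ge-S+\delta'\tr_\omega\omega_v .$$
By \eqref{amgm}, $F$ is bounded at the maximum point. Thus $B\le C_{\delta'}-\delta'v$ everywhere. Fixing $\delta'$ much smaller than $\delta$, we conclude that
$$\omega^n\le Ce^{-c|x|}dx,\qquad F\le C(1+|x|).$$
Therefore the densities of $\omega^n$ and $\omega_v^n$ with respect to $\omega_Y^n$ are bounded in $L^p$ for some $p>1$. For the classes $\omega_0+\ep\omega_Y$, with $\omega_0$ semi-positive and big, such a bound controls the oscillation of the potential uniformly \cite{EGZ,DP}. So $|\varphi|+|v|\le C$.

\emph{Step 3.} The function $F+\Lambda\tilde\varphi$ has a minimum off $E$. There $\tau\le C$ by \eqref{two}, so $F\ge-C$. This gives $F\ge\Lambda\beta-C$ everywhere.

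The function $F-\Lambda\tilde\varphi+v-\varphi$ has a maximum off $E$. There $\tr_\omega\omega_v\le C$ by \eqref{two}, so $F\le C$ by \eqref{amgm}. This gives $F\le C-\Lambda\beta$ everywhere.
\end{proof}

\subsection{Higher order estimates}
Here we follow \cite{CC}, with the barrier $\beta$ inserted as in \cite{PT}.

\begin{lemm}\label{lp}
For each $p<\infty$, the functions $w$ and $\tau$ are uniformly bounded in $L^p_{\rm loc}(Y\setminus E)$.
\end{lemm}

\begin{proof}
For large $\gamma=\gamma(p)$ put
$$U=we^{-\gamma(F+\Lambda\tilde\varphi)},\qquad h=(\gamma-1)F+\gamma\Lambda\tilde\varphi .$$
The function $U$ vanishes to high order along $E$, which justifies the integrations by parts below. The Aubin-Yau inequality $\Delta\log w\ge w^{-1}\Delta_YF-C\tau$ and \eqref{two} give
$$\Delta\log U\ge w^{-1}\Delta_YF+\gamma\tau-C\gamma .$$
Moreover $(\gamma-1)\Delta_YF\ge\Delta_Yh-\gamma\Lambda w$, and $w^{-1}U^p\omega^n=U^{p-1}e^{-h}\omega_Y^n$. Completing a square, and using $|\cdot|^2_{\omega_Y}\le w|\cdot|^2_\omega$ on $1$-forms, we find
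$$\int U^{p-1}e^{-h}\Delta_Yh\,\omega_Y^n\ge-\frac{p^2}4\int U^p|\nabla\log U|_\omega^2\,\omega^n .$$
On the other hand, $\int U^p\Delta\log U\,\omega^n=-p\int U^p|\nabla\log U|^2_\omega\,\omega^n$. For $\gamma-1\ge p/4$ these combine to give
$$\int U^p\tau\,\omega^n\le C_0\int U^p\omega^n .$$
Where $\tau\le2C_0$ we have $F\ge-C$ and $w\le Ce^F$, so $U\le C$. Hence $\int U^p\omega^n\le C$. The lemma follows from Lemma \ref{c0} and $\tau\le Cw^{n-1}e^{-F}$.
\end{proof}

\begin{prop}\label{ck}
On each compact subset of $Y\setminus E$, the metrics $\omega_\ep$ are uniformly equivalent to $\omega_Y$ and uniformly bounded in every $C^k$.
\end{prop}

\begin{proof}
Work in a coordinate ball. Let $H=\log\det(g_{i\bar j})$, which is bounded and satisfies $\Delta H=-S$, and let $w_0=\sum_i g_{i\bar i}$. Since $S$ is the potential of a bounded holomorphic vector field, $|\nabla S|^2\le Cw_0$. Bochner's formula, with $R_{i\bar j}=-H_{i\bar j}$, gives
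\begin{align*}
e^{-H/2}\Delta(e^{H/2}|\nabla H|^2)={}&\big|\nabla\nabla H+\tfrac12\nabla H\otimes\nabla H\big|^2+|\nabla\bar\nabla H|^2\\
&-2{\rm Re}\langle\nabla S,\nabla H\rangle-\tfrac S2|\nabla H|^2 .
\end{align*}
Also $\Delta w_0\ge\sum_kH_{k\bar k}\ge-w_0|\nabla\bar\nabla H|$. So $Q=e^{H/2}|\nabla H|^2+w_0$ satisfies $\Delta Q\ge-Cw_0Q$.

Testing $\Delta H=-S$ against $\eta^2H$, for a cut-off function $\eta$, bounds $Q$ in $L^1_{\rm loc}$. The operator $e^H\Delta$ has divergence form. By Lemma \ref{lp}, its eigenvalues and their inverses are bounded in every $L^p$, as is $w_0$. Moser iteration then bounds $Q$ locally (\cite{Tru}; compare \cite[I, Proposition 6.1]{CC}).

Thus $\omega$ is uniformly equivalent to $\omega_Y$ and $H$ is uniformly Lipschitz. The $C^{2,\alpha}$-estimate of \cite{Wa} and Schauder theory finish the proof.
\end{proof}

\section{The existence criterion}

\subsection{Proof of Theorem \ref{main1}}
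Necessity follows from Lemma \ref{var} (1) and (2).

Assume \eqref{stab}. By Lemma \ref{c0} and Proposition \ref{ck}, a subsequence of the $\omega_\ep$ converges smoothly on $Y\setminus E=M_{\rm reg}$ to a K\"ahler metric $\omega$ with scalar curvature $\bar S$ and bounded potentials. Since $M$ is normal, $\omega$ extends as a positive current in $2\pi c_1(L)$. Its Legendre function $u\in\cH$ is the locally smooth limit of the $u_\ep$.

For $f\in\cC^\infty$, Lemma \ref{ibp} and Fatou's lemma give
$$\cL(f)=\lim\cL_\ep(f)=\lim D(u_\ep,f)\ge D(u,f).$$
By Lemma \ref{unif} and dominated convergence,
$$\cL(u)\le\liminf\cL_\ep(u_\ep)=\lim D(u_\ep,u_\ep)=D(u,u).$$
Lemma \ref{var} (3) shows that $u$ minimizes $\cK$, and that it is unique up to $W$-invariant affine functions. Adding such a function corresponds to acting by the center of $G$. \qed

\subsection{The $\mathbb Q$-Fano case}
Let $L=-K_M$ with its natural linearization. Then $\lambda_A=1+2\rho(\nu_A)$ on $\partial^+P$ \cite[Lemma 3.1]{LTZ}. With $b=bar(P_+)$, the divergence theorem gives, as in \cite{LZZ},
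$$\cL(f)=\int_{P_+}\langle y-b,\nabla f\rangle\pi\,dy+\int_{P_+}\langle b-2\rho,\nabla f\rangle\pi\,dy .$$
The first integral is at least $\int(f-f(b))\pi\,dy\ge0$, and it vanishes only if $f$ is affine on $P_+$. Under \eqref{bary} the second is non-negative, and it vanishes only if $\nabla f$ is central. So \eqref{bary} implies \eqref{stab}. The converse follows by testing the functions which are linear on $P_+$.

In this case the minimizer is K\"ahler-Einstein, by the following argument from \cite{BBEGZ}. Up to a constant,
$$\cK(u)=\int_G\log\frac{\omega^n}{e^{-\psi}dV_G}\,\omega^n+\int_{P_+}u\pi\,dy .$$
Let $u$ be the minimizer, and add a constant so that $e^{-\psi}dV_G$ and $\omega^n$ have the same mass. Since $M$ is klt, there is $u'\in\cH$ with $(\omega')^n=e^{-\psi}dV_G$ \cite{EGZ,BBEGZ}. Young's inequality gives
$$\cK(u')=\int\big(\langle y,\nabla u'\rangle-\psi(\nabla u')\big)\pi\,dy\le\int u\pi\,dy .$$
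By Jensen's inequality, $\cK(u)>\int u\pi\,dy$ unless $\omega^n=e^{-\psi}dV_G$. So minimality forces this equation, which is the K\"ahler-Einstein equation.

\section{Test configurations of toric manifolds}

Here $G$ is a torus, so that $\cL(f)=\int_{\partial P}f\,d\sigma-\bar S\int_Pf\,dy$. We prove the conjecture of Codogni and Stoppa \cite{CS} for the maximal torus of a toric manifold. Passing to an initial filtration is an idea from \cite{Sz,CS}, which is also used for the example in \cite{JL}.

\begin{prop}\label{equiv}
Let $(M,L)$ be a polarized toric manifold satisfying \eqref{kps}. Then every normal ample test configuration $(\mathcal X,\mathcal M)$ has $DF\ge0$, with equality only if it is a product.
\end{prop}

We rescale so that $L$ and $\mathcal M$ are line bundles. Sums over $m$ run through $kP\cap\mathbb Z^n$.

\begin{lemm}\label{EM}
For $f$ continuous and convex on $P$,
$$\sum_mf(m/k)\ge k^n\int_Pf\,dy+\frac{k^{n-1}}2\int_{\partial P}f\,d\sigma+o(k^{n-1}).$$
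\end{lemm}

\begin{proof}
Let $I_kf$ be the multilinear interpolation of $f$ on the cubes of $k^{-1}\mathbb Z^n$ contained in $P$, and let $I_kf=f$ elsewhere. By convexity, $I_kf\ge f$. The signed measures
$$f\mapsto k^{1-n}\Big(\sum_m f(m/k)-k^n\int_PI_kf\,dy\Big)$$
have bounded total variation, because the contributions away from $\partial P$ cancel. By the Euler-Maclaurin formula they converge to $\frac12d\sigma$ on smooth functions. Hence they do so on continuous functions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{equiv}]
\emph{Step 1: semistability.} For $s\in H^0(M,kL)$, let ${\rm ord}(s)$ be the least $\lambda\in\mathbb Z$ such that $t^\lambda s$ extends over $\mathcal X$, where $t$ is the coordinate on the base. Let $\ld(s)\in kP\cap\mathbb Z^n$ be the lexicographically largest exponent of $s$. Put
$$g(k,m)=\min\{{\rm ord}(s)\mid \ld(s)=m\}.$$
This function is subadditive and $O(k)$, and its values in degree $k$ are the jumping numbers of ${\rm ord}$. Hence \cite{BHJ}
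$$\sum_mg(k,m)=b_0k^{n+1}+b_1k^n+O(k^{n-1}),\qquad {\rm Vol}(P)\cdot DF=2b_1-\bar Sb_0 .$$
The limits $\lim_jg(jk,jm)/(jk)$ define a bounded convex function $f$ on ${\rm Int}(P)$, and $b_0=\int_Pf\,dy$ \cite{BC}. It extends continuously to the polytope $P$ \cite[Theorem 10.3]{Ro}. The defect $d(k,m)=g(k,m)-kf(m/k)$ is non-negative, so Lemma \ref{EM} gives
$${\rm Vol}(P)\cdot DF\ge\cL(f)+2\limsup_k k^{-n}\sum_md(k,m).$$
By \eqref{kps} and uniform approximation, $\cL(f)\ge0$. Thus $DF\ge0$. From now on suppose $DF=0$. Then $\cL(f)=0$ and $\sum_md(k,m)=o(k^n)$.

\emph{Step 2: $f$ is affine with integer coefficients.} Let $f$ be differentiable at an interior point $y_0$, and let $\delta>0$. On a small ball around $y_0$, all subgradients of $f$ are within $\delta$ of $\nabla f(y_0)$. For large $k$ and each $i$, this ball contains neighbours $m/k$ and $(m+e_i)/k$ whose defects are both less than $\delta$. As $g$ is integer valued, $\partial_if(y_0)$ is within $2\delta$ of an integer.

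So $\nabla f$ is integral wherever it exists. It follows that $f=\xi(y)+c$ near $y_0$, with $\xi$ integral. Looking at the defects again, ${\rm dist}(kc,\mathbb Z)\to0$, so $c\in\mathbb Z$.

Thus $f$ is a supremum of integral affine functions. Their values at the vertices of $P$ are integers bounded from above, so by Dickson's lemma finitely many of them suffice. Now \eqref{kps} shows that $f$ is affine, and its coefficients are integers.

The defect is therefore integer valued and subadditive. Its zero set $\Sigma$ is a semigroup containing all but $o(k^n)$ points of $kP\cap\mathbb Z^n$.

\emph{Step 3: the central fiber is integral.} We have $\mathcal X_0={\rm Proj}\,A$, where $A=\bigoplus A_{k,\lambda}$ is the graded ring associated to ${\rm ord}$. For $0\ne a\in A_{k,\lambda}$, let $\ld(a)$ be the least leading exponent of a representative. Then $g(k,\ld a)=\lambda$, and a subspace of dimension $j$ has exactly $j$ leading exponents. Also $\ld(ab)\le\ld a+\ld b$ when $ab\neq0$.

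Call $a$ \emph{good} if $(k,\ld a)\in\Sigma$. Since $g$ is additive on $\Sigma$, a product of good elements is non-zero and good, and the leading exponents add.

The ring $A$ is the quotient of the normal domain $\bigoplus_kH^0(\mathcal X,k\mathcal M)$ by $t$. So all its associated primes have dimension $n+1$. Hence every non-zero bihomogeneous ideal has dimension at least $ck^n$ in infinitely many degrees $k$, and it contains a good element. Applying this to $aA$ and $bA$ shows that $ab\ne0$ for non-zero bihomogeneous $a,b$. So $A$ is a domain.

\emph{Step 4: the central fiber degenerates to $M$.} Let $a\ne0$ be bihomogeneous. Any two flags have a common adapted basis. So in each degree $l$ there is a bihomogeneous basis $\{b_i\}$ for which the $\ld b_i$ are distinct and the $\ld(ab_i)$ are distinct. For large $l$, some $b=b_i$ is such that both $b$ and $ab$ are good. Put
$$\val(a)=\ld(ab)-\ld b .$$
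For any other good $b'$, considering $abb'$ gives $\val(a)\le\ld(ab')-\ld b'$, with equality if $ab'$ is good. By taking products, one $b$ can be made to serve for finitely many $a$.

It follows that $\val$ is well defined, additive on products and ultrametric, and that it has one-dimensional leaves. For $a\in A_{k,\lambda}$ we have $\lambda=kf(\val(a)/k)$, so different $\lambda$ give different values. Hence the value semigroup $\Gamma$ contains $\Sigma$, and has exactly $\#(kP\cap\mathbb Z^n)$ points in degree $k$.

Suppose that $(k_0,m_0)\in\Gamma$ with $m_0\notin k_0P$. Adding $\lfloor k/2k_0\rfloor(k_0,m_0)$ to points of $\Sigma$ produces at least $ck^n$ points of $\Gamma$ in degree $k$ outside $kP$. This contradicts the count. So $\Gamma$ consists of all lattice points in the cone over $P$. By \cite[Theorem 1]{An}, the polarized variety $\mathcal X_0$ degenerates flatly to ${\rm Proj}\,\mathbb C[\Gamma]=(M,L)$.

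In a suitable Hilbert scheme, each of $M$ and $\mathcal X_0$ now lies in the orbit closure of the other. So the two orbits coincide, and all polarized fibers of $\mathcal X$ are isomorphic. A torsor over $\mathbb C$ under a linear algebraic group is trivial, so $\mathcal X$ is a product.
\end{proof}

\section{A $K$-polystable compactification of $(\mathbb C^*)^3$}

Put $s(t)=3+t$, $\kappa(t)=(3t+5)/4$ and $t_0=\sqrt3$. We consider polytopes
$$P=\{(t,y,z)\mid T_-\le t\le T_+,\ |y|\le h(t),\ |z|\le s(t)\},$$
where $0<T_-<t_0<T_+$. The function $h$ is positive, concave and rational piecewise linear. Its slopes, from left to right, are
\begin{equation}\label{slopes}
N_-,\ N_--1,\dots,1,\ 0,\ -\tfrac12,\ -1,\ -\tfrac32,\ -2,\ -3,\dots,-N_+ ,
\end{equation}
and $h=3-t$ near $t_0$.

Consecutive slopes are Farey neighbours and the extreme slopes are integers. So the polygon $\{|y|\le h(t)\}$ is Delzant. The two remaining normals of $P$ are $(-1,0,\pm1)$, so $P$ is Delzant too.

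Let $q(t)\in\{1,2\}$ be the denominator of $h'(t)$. Let $I_\pm$ be the closed interval between $t_0$ and $T_\pm$, and define the signed measures
$$\mu_\pm=g\,dt|_{I_\pm}+s(T_\pm)h(T_\pm)\delta_{T_\pm},\qquad g=\frac sq-\kappa h .$$
On the piece containing $t_0$ we have
\begin{equation}\label{R}
g=\tfrac34(t^2-1)=R'',\qquad R=\tfrac1{16}(t^2-3)^2 .
\end{equation}

\begin{prop}\label{constr}
The function $h$ can be chosen so that
\begin{enumerate}
\item $\kappa h<s$ everywhere, and $\kappa h>s/2$ where $q=2$;
\item both $\mu_+$ and $\mu_-$ annihilate the affine functions of $t$.
\end{enumerate}
\end{prop}

\subsection{Construction of the polytope}
As in Donaldson's unstable surfaces \cite{Do1}, we use edges with large normals to make the boundary measure small. The difficulty is to satisfy (2) exactly, with rational data. For this we use Liouville's identity from Waring's problem.

\begin{lemm}\label{waring}
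Let $m\ge8$ be an integer, and let $a_2>0$ and $a_4$ be rational numbers with
\begin{equation}\label{region}
0<a_4-\frac{a_2^2}{6m}<\frac{a_2^2}{3m^2}.
\end{equation}
Then there are distinct positive rationals $x_1,\dots,x_{12m}$ with $\sum x_i^2=a_2$ and $\sum x_i^4=a_4$.
\end{lemm}

\begin{proof}
By Lagrange's theorem, $\frac1{12}(a_4-\frac{a_2^2}{6m})=\zeta_1^2+\dots+\zeta_4^2$ with $\zeta_i$ rational. Let $n_1,\dots,n_m$ consist of the eight numbers $\frac{a_2}{6m}\pm\zeta_i$ and of $m-8$ copies of $\frac{a_2}{6m}$. They are positive by \eqref{region}, and
$$\sum n_j=a_2/6,\qquad\sum n_j^2=a_4/6 .$$
For $w\in\mathbb Q^4$ with $|w|^2=n_j$, consider the twelve numbers $|w_k\pm w_l|$ with $k<l$. Their squares sum to $6n_j$ and their fourth powers sum to $6n_j^2$. Rational points are dense on the sphere $|w|^2=n_j$. So we can choose such a $w$ for each $j$ in turn, keeping all the resulting numbers distinct and non-zero.
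\end{proof}

\begin{proof}[Proof of Proposition \ref{constr}]
The two sides of $t_0$ are independent. Fix a sign $e=\pm1$, and write $T=T_e$, $N=N_e$, $\mu=\mu_e$. Slopes will be measured in the outward variable $et$. We use the values
\begin{equation}\label{values}
s(t_0)=3+\sqrt3,\qquad\kappa(t_0)h(t_0)=\tfrac32+\sqrt3 .
\end{equation}
Thus, for $t$ near $t_0$ and $h$ near $h(t_0)$, the density $g$ is close to $\frac32$ if $q=1$, and to $-\frac{\sqrt3}2$ if $q=2$.

\emph{Step 1: a real solution.} Take a rational $t_2$ with $\tau=e(t_2-t_0)>0$ small. Take $N$ with $N-1-e=24m$, where $m\ge8$ is so large that $\eta=1/(N\tau)$ is small. Put $c=t_2+e/N$.

For $t_1$ between $t_0$ and $t_2$, and $T$ beyond $c$, let $h_0$ start from $h_0(t_0)=3-t_0$ with outward slopes
$$-e,\qquad-e-\tfrac12,\qquad-e-1,\qquad-N$$
on the successive intervals with end points $t_0,t_1,t_2,c,T$. Let $\mu^0$ be the corresponding measure. Introduce
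$$\xi=|t_1-t_0|/\tau,\qquad\zeta=h_0(T)/\tau,$$
so that $|T-c|=\tau\eta\,(h_0(c)-\tau\zeta)$.

Use $|t-t_0|/\tau$ as the variable of integration on the first three intervals, and $h_0$ on the last. We see that $\tau^{-1}\mu^0(1)$ and $\tau^{-2}\mu^0(e(c-t))$ are polynomials in $(\xi,\zeta,\tau,\eta)$. At $\tau=\eta=0$ they are
$$\tfrac32\xi-\tfrac{\sqrt3}2(1-\xi)+(3+\sqrt3)\zeta\qquad\text{and}\qquad\tfrac34-\tfrac{3+\sqrt3}4(1-\xi)^2 .$$
These have a common zero, with non-zero Jacobian, at
$$1-\xi=\sqrt{3/(3+\sqrt3)}\in(0,1),\qquad\zeta=\tfrac12\xi(1-\xi)>0 .$$
By the implicit function theorem, such a zero persists for small $\tau$ and $\eta$.

The whole interval $I_e$ lies within $O(\tau)$ of $t_0$. On it $h_0\le h_0(t_0)+O(\tau)$, with equality up to $O(\tau)$ where $q=2$. So \eqref{values} gives (1) for $h_0$. We now fix $t_2$ and $N$.

\emph{Step 2: rational parameters.} Consider the map
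$$(t_1,T)\mapsto(a_2,a_4)=\Big(-\frac{\mu^0(1)}{\kappa(c)},\ -8\mu^0(t-c)\Big).$$
By Step 1, it is a local diffeomorphism near a point $(t_1^*,T^*)$ which it sends to $(0,0)$.

This map is polynomial with \emph{rational} coefficients. Indeed, the irrational number $t_0$ enters only through the integral of $\ell g$ from $t_0$ to $t_1$, with $\ell$ affine. By \eqref{R} this integral is $(\ell R'-\ell'R)(t_1)$, because $R(t_0)=R'(t_0)=0$.

The region defined by $a_2>0$ and \eqref{region} is open and has $(0,0)$ in its closure. So there are rational $(t_1,T)$, arbitrarily close to $(t_1^*,T^*)$, whose image lies in this region. Take $x_1,\dots,x_{12m}$ from Lemma \ref{waring}. Since $x_i\le\sqrt{a_2}$, we may assume that $x_i<\min(1/N,|T-c|)$.

\emph{Step 3: the function $h$.} Set
$$h=h_0-\sum_{i=1}^{12m}\max(x_i-|t-c|,0).$$
This replaces the jump of size $24m$ in the slope at $c$ by unit jumps at the distinct points $c\pm x_i$. So $h$ is concave with the slopes \eqref{slopes}. Neither $q$ nor the value at $T$ has changed. Hence $h$ is positive and (1) still holds. Finally, since $\kappa'=\frac34$,
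$$\mu(1)=\mu^0(1)+\kappa(c)\sum x_i^2=0,\qquad\mu(t-c)=\mu^0(t-c)+\tfrac18\sum x_i^4=0 .$$
This proves (2).
\end{proof}

\subsection{Stability of the polytope}

\begin{prop}\label{stable}
For $h$ as in Proposition \ref{constr}, the polytope $P$ satisfies \eqref{kps}, but $\cL(|t-\sqrt3|)=0$.
\end{prop}

\begin{proof}
The measure $d\sigma$ is $q^{-1}dt\,dz$ on $\{|y|=h\}$, it is $dt\,dy$ on $\{|z|=s\}$, and it is $dy\,dz$ on the two ends. Also $\kappa=\frac34s-1$. So for a function $f$ of $t$ alone,
$$\int_{\partial P}f\,d\sigma-\frac34\int_Pf=4\mu_+(f)+4\mu_-(f).$$
By Proposition \ref{constr} (2), we get $\bar S=\frac34$ and $\cL(t)=\cL(|t-\sqrt3|)=0$. By symmetry, $\cL(y)=\cL(z)=0$.

Let $f$ be continuous and convex on $P$. Define the convex functions
$$f_1(t,y)=\frac14\int_{-1}^1\big(f(t,y,\xi s(t))+f(t,-y,\xi s(t))\big)\,d\xi,\qquad f_0(t)=f_1(t,0).$$
We claim that $\cL(f)\ge\cL(f_1)\ge\cL(f_0)\ge0$.

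First, averaging in $z$ changes only the integral over $\{|z|=s\}$. By convexity it lowers this integral, unless $f$ is affine in $z$.

Next, $\phi=f_1-f_0$ is even and convex in $y$ and vanishes at $y=0$. So $\phi\ge0$ and $\int_{-h}^h\phi\,dy\le h\,\phi(t,h)$. Discarding the two ends, we get
$$\cL(\phi)\ge\int_{T_-}^{T_+}\Big(\frac{4s}q-2\kappa h\Big)\phi(t,h(t))\,dt .$$
By Proposition \ref{constr} (1), this is positive unless $\phi=0$.

Lastly, on $I_\pm$ the measure $\mu_\pm$ is negative on the interval where $q=2$, and positive on both sides of it. Let $\ell$ be the affine function which agrees with $f_0$ at the ends of that interval. Then $f_0-\ell$ is non-positive inside the interval and non-negative outside. So $\mu_\pm(f_0)=\mu_\pm(f_0-\ell)\ge0$, with equality only if $f_0=\ell$ on $I_\pm$. The claim is proved.

Suppose that $\cL(f)=0$. Then $f$ is affine in $z$, and $f_1$ is affine on each side of $t=\sqrt3$. An average of convex functions is affine only if each of them is. So $f(t,y,\pm s(t))$ are affine on each side, and there $f=\ell_1+\ell_2\,z/s$ with $\ell_1,\ell_2$ affine in $(t,y)$.

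If $f$ is rational piecewise linear, it is therefore given by a single rational affine function on each side. These two functions agree on the plane $t=\sqrt3$, so they coincide. Thus $f$ is affine.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
We begin with a remark on a smooth polarized compactification for which $\cL$ vanishes on $W$-invariant affine functions. Suppose that it has an extremal metric. By Calabi's theorem on the isometry group, we may take the metric $K\times K$-invariant. As in Proposition \ref{ext}, its scalar curvature is a $W$-invariant affine function of $y$, and Lemma \ref{ibp} shows that it equals $\bar S$. Then \eqref{EL} holds, and Lemma \ref{var} (2) gives \eqref{stab}. The same argument applies to any cscK metric.

Let $X$ be the polarized toric threefold of Proposition \ref{stable}. Let $M'$ be a smooth cscK compactification of $G'$, with polytope $P'$; if $G'$ is a torus we take a projective space. By the remark, $P'$ satisfies \eqref{stab}. On $M=X\times M'$ we have
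$$\cL(f)=\int_{P'_+}\cL_P\big(f(\cdot,y')\big)\pi(y')\,dy'+\int_P\cL_{P'}\big(f(p,\cdot)\big)\,dp .$$
For continuous $f\in\cC$, both integrands are continuous and non-negative.

Let $f$ be rational piecewise linear with $\cL(f)=0$. Then $f(p,\cdot)$ is affine for all $p$. Also $f(\cdot,y')$ is affine for rational $y'$, and hence for all $y'$. So $f$ is both polynomial and piecewise linear, that is, affine. This proves \eqref{kps}.

The function $|t-\sqrt3|$ violates \eqref{stab}. By the remark, $M$ has no extremal metric in the given class. When $G$ is a torus, Proposition \ref{equiv} gives $K$-polystability with respect to all normal ample test configurations. \qed

\end{document}
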